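\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\SU{\mathrm{SU}}\def\U{\mathrm U}\def\Gt{\mathrm G_2}
\def\eps{\epsilon}\def\cH{\mathcal H}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\Ric{\operatorname{Ric}}\def\Re{\operatorname{Re}}\def\fp{\operatorname{f.p.}}
\begin{document}

\title{Compact Nearly Parallel $\Gt$-Manifolds from a Sine Cone Desingularisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct compact simply connected proper nearly parallel $\Gt$-manifolds by desingularising both vertices of the sine cone over finite quotients of $S^3\times S^3$. The bubbles are two of the asymptotically conical $\Gt$-manifolds $X_{m,n}$ of Foscolo--Haskins--Nordstr\"om. For ratios $m/n$ in a compact subset of $(0,1]$, we show that a desingularising sequence exists if and only if the pair of ratios approaches the unit circle from the inside.

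This gives a global version of the local desingularisation of Salamon and Singhal. It produces inhomogeneous structures in infinitely many homotopy types, without computer assistance.
\end{abstract}

\section{Introduction}

A nearly parallel $\Gt$-structure on a seven-manifold is a positive three-form $\varphi$ with
\[d\varphi=4*_\varphi\varphi .\]
Its metric is Einstein, and the metric cone has holonomy contained in $\mathrm{Spin}(7)$. The structure is proper if the holonomy is all of $\mathrm{Spin}(7)$. The classical proper examples are homogeneous or come from squashing a $3$-Sasakian metric \cite{FKMS,GS}. Salamon and Singhal \cite[\S5]{SS} found an inhomogeneous one on the Berger space by a computer-assisted shooting argument. Zhou \cite{Zh} has since introduced a surgery with Taub--NUT bubbles. He carries it out for nearly K\"ahler structures on $S^2\times S^4$, and describes many nearly parallel examples, for which the analytic details are omitted.

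Another approach starts from the sine cone over a nearly K\"ahler six-manifold, which is nearly parallel but has two conical points. One tries to replace each of them by a small asymptotically conical (AC) $\Gt$-manifold. The analogous picture in dimension six underlies the examples of Foscolo--Haskins \cite{FH}. In dimension seven, Schiemanowski \cite{Sch} found a topological obstruction, which excludes bubbles of rate less than $-7/2$. Salamon and Singhal \cite[\S6]{SS} smoothed one vertex of the sine cone over $(S^3\times S^3)/\Z_4$ with the AC $C_7$ metric. They proposed this as a prototype for compact examples, and left the second vertex open. We know of no earlier compact example obtained in this way.

In this article we smooth both vertices. For coprime positive integers $m,n$, let $X_{m,n}$ be the AC $\Gt$-manifold of \cite{FHN}; the $C_7$ metric is $X_{1,1}$. Call a quadruple $D=(m_-,n_-,m_+,n_+)$ of positive integers \emph{admissible} if
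\[
m_\pm\le n_\pm,\qquad \gcd(m_\pm,n_\pm)=\gcd(m_\pm,\,m_\mp+n_\mp)=1,
\]
and put
\[
k_\pm=m_\pm/n_\pm,\qquad \delta=1-k_-^2-k_+^2 .
\]
We associate to $D$ a finite group $\Gamma$ acting freely on $S^3\times S^3$, and a closed simply connected manifold $M(D)$ with $b_2=2$. It is obtained from the sine cone over $(S^3\times S^3)/\Gamma$ by inserting free quotients of $X_{m_-,n_-}$ and $X_{m_+,n_+}$ at the vertices. Throughout the paper $k_0\in(0,1)$ is fixed but arbitrary, and $k_\pm\ge k_0$.

\medskip\noindent
\textbf{Theorem \ref{thm:main}} \textit{There is $\delta_0>0$ such that, for every admissible $D$ with $0<\delta<\delta_0$, the manifold $M(D)$ carries a proper nearly parallel $\Gt$-structure which is $\SU(2)\times T^2$-invariant and not locally homogeneous. As $\delta\to0$ these structures desingularise the sine cone at both vertices.}

\medskip
The precise meaning of the last sentence is given in Definition \ref{def:des}. Admissible data accumulate from the inside at every point of the arc $k_-^2+k_+^2=1$, and they realise infinitely many homotopy types (Proposition \ref{prop:top}). The condition on $\delta$ is sharp. In the next statement $V(k)$ is the renormalised volume of the bubble, and no symmetry is assumed.

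\medskip\noindent
\textbf{Theorem \ref{thm:nec}} \textit{Suppose that a sequence of nearly parallel structures on manifolds $M(D)$ desingularises the sine cone with scales $\eps_\pm$. Then $\eps_+/\eps_-\to1$, eventually $\delta>0$, and}
\[
\delta=\bigl(28\,(V(k_-)+V(k_+))+o(1)\bigr)\,\eps_- .
\]

\medskip
In particular $|\Gamma|\to\infty$ along any such sequence, so the manifolds collapse and the convergence takes place on finite covers. For these manifolds, the most literal compact version of the theorem of \cite[\S6]{SS}, with a fixed link, is therefore false. We do not exclude other bubbles or trees of bubbles, and we obtain no new structure on the Berger space.

The mechanism is as follows. Each bubble determines a class in $H^3(S^3\times S^3)$, and the linearised equation transports this class from one vertex to the other. The two classes cannot agree if the bubbles have the same symmetry group. We place them so that they single out different factors of $\SU(2)^3$, and the mismatch is then exactly $\delta$. At the next order it is balanced by the renormalised volumes. We determine the sign of their sum by comparison with an explicit closed $\Gt$-structure, using Hitchin's variational principle \cite{Hi}.

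Cohomological matching conditions of this kind go back to Karigiannis \cite{Ka} and Schiemanowski \cite{Sch}. The renormalised volume of ALE four-manifolds was introduced by Biquard--Hein \cite{BH}, and it appears in Ozuch's obstructions to Einstein desingularisation \cite{Oz}. In the analysis we solve a weaker equation and then show that the extra torsion vanishes. This follows Joyce \cite[\S10.3]{Jo}, and is related to the conformal rigidity results of Cleyton--Ivanov \cite{CI}.

\paragraph{Organisation of the paper.}
Section \ref{s:pre} contains the facts we need about $\Gt$-structures and the sine cone. In Section \ref{s:bub} we estimate the bubbles uniformly in $m/n$ and bound their renormalised volumes. Section \ref{s:bal} defines $M(D)$ and proves Theorem \ref{thm:nec}. Section \ref{s:lin} constructs an approximate solution and inverts the linearised operator, and Section \ref{s:sol} proves Theorem \ref{thm:main}.

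\section{Preliminaries}\label{s:pre}

\subsection{Nearly parallel $\Gt$-structures}

Write $\psi=\Theta(\varphi)=*_\varphi\varphi$. We use the following standard facts \cite{Br,Jo}. First,
\begin{equation}\label{eq:Theta}
\Theta(\varphi+\chi)=\psi+*\bigl(\tfrac43\pi_1+\pi_7-\pi_{27}\bigr)\chi+O(|\chi|^2).
\end{equation}
Second, $\nu\mapsto*(\nu\wedge\varphi)$ equals $2$ on $\Lambda^2_7$ and $-1$ on $\Lambda^2_{14}$. Third, if $\pi_7d\varphi=3\tau_1\wedge\varphi$, then $\pi_7d\psi=4\tau_1\wedge\psi$.

\begin{lemma}\label{lem:conf}
Suppose that $d\varphi=\lambda\psi+Y_0\wedge\varphi$ on a closed manifold, for a function $\lambda>0$ and a one-form $Y_0$. Then $\tilde\varphi=(\lambda/4)^3\varphi$ satisfies $d\tilde\varphi=4\tilde\psi+Y\wedge\tilde\varphi$ with $Y=Y_0+3\,d\log\lambda$. In the metric of $\tilde\varphi$,
\begin{equation}\label{eq:curl}
dY\wedge\tilde\psi=-2*Y,\qquad \|dY\|_{L^2}^2=12\|Y\|_{L^2}^2 .
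\end{equation}
\end{lemma}

\begin{proof}
The first claim follows by differentiation. Dropping tildes and differentiating again gives $4d\psi+dY\wedge\varphi-4Y\wedge\psi=0$. Since $\pi_7d\psi=\frac43Y\wedge\psi$, we get $\pi_7dY=-\frac23*(Y\wedge\psi)$. Hence $dY\wedge\psi=-2*Y$ and $|\pi_7dY|^2=\frac43|Y|^2$. By Stokes' theorem,
\[
4\|Y\|^2-\|dY\|^2=\int dY\wedge dY\wedge\varphi=4\int Y\wedge dY\wedge\psi=-8\|Y\|^2 .\qedhere
\]
\end{proof}

\subsection{The sine cone over $S^3\times S^3$}

Let $N=S^3\times S^3$, with left-invariant coframes $e^i,f^i$ on the two factors. We take $de^1=-e^{23}$, $df^1=-f^{23}$ and cyclically, with $e^3,f^3$ dual to the direction of the quaternion $i$. The group $\SU(2)^3$ acts by $(g_1,g_2)\mapsto(h_1g_1h_3^{-1},h_2g_2h_3^{-1})$. It preserves the nearly K\"ahler structure given by
\[
\omega_0=\sum e^i\wedge f^i,\qquad\omega=\tfrac{\sqrt3}{18}\omega_0,\qquad d\omega=3\Omega_+,\qquad d\Omega_-=-2\omega^2,\qquad \Omega=\Omega_++i\Omega_- .
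\]
Orient $N$ by $\omega^3$, let $\star$ be its Hodge star, and put $\Upsilon=\int_N\omega_0^3/6=-\int_Ne^{123}\wedge f^{123}>0$. The torsion-free cone and the nearly parallel sine cone are
\[
\varphi_C=t^2dt\wedge\omega+t^3\Omega_+,\qquad
\varphi_S=\sin^2t\,dt\wedge\omega+\sin^3t\,\Re(e^{it}\Omega).
\]
For a metric $dt^2+\phi(t)^2g_N$, a three-form $\alpha$ and a two-form $\nu$ on $N$, we have
\begin{equation}\label{eq:star}
*(\alpha+dt\wedge\nu)=-dt\wedge\star\alpha+\phi^2\star\nu .
\end{equation}

Let $\cH$ be the plane of harmonic three-forms on $N$. Its elements are $\SU(2)^3$-invariant. Their wedge products with $\omega$ and $\Omega_\pm$ vanish, because there are no invariant five-forms, and because $\Omega_+$ is exact and $\Omega_-$ is coexact. So they have type $\Lambda^3_{27}$ for both $\varphi_C$ and $\varphi_S$. Since $\star^2=-1$ on $\cH$, the form $h_t=e^{4t\star}h$ satisfies
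\begin{equation}\label{eq:ht}
dh_t=-4*_Sh_t,\qquad h_0=h_{\pi/2}=h_\pi=h\qquad(h\in\cH).
\end{equation}
By \eqref{eq:Theta}, it solves the linearised nearly parallel equation.

The involution $\sigma(g_1,g_2)=(g_1^{-1},g_2g_1^{-1})$ exchanges the first and third factors of $\SU(2)^3$. It reverses orientation, and $\sigma^*\omega=-\omega$, $\sigma^*\Omega=-\bar\Omega$. Hence $\iota(t,x)=(\pi-t,\sigma x)$ preserves $\varphi_S$, and $\iota^*h_t=(\sigma^*h)_t$. In cohomology,
\begin{equation}\label{eq:sigma}
\sigma^*[e^{123}]=-[e^{123}],\qquad\sigma^*[f^{123}]=[f^{123}]-[e^{123}].
\end{equation}

\subsection{A spectral gap}

Let $\mathrm{Pin}(2)=S^1\cup jS^1\subset\SU(2)$. From now on \emph{invariant} means invariant under
\[G=\mathrm{Pin}(2)\times\SU(2)\times\mathrm{Pin}(2).\]
The metric on $N$ is the normal metric induced by $-\frac1{12}$ times the Killing form. The corresponding Casimir operator acts by $6\sum j_i(j_i+1)$ on the representation with spins $(j_1,j_2,j_3)$. A $\mathrm{Pin}(2)$-fixed vector exists only for even integer spin. Hence the Casimir eigenvalue is at least $36$ on each non-trivial irreducible representation containing an invariant vector.

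\begin{lemma}\label{lem:gap}
An invariant coexact two-form on $N$ which is an eigenform of $\Delta$ with eigenvalue at most $12$ is a multiple of $\omega$. The sine cone has no non-zero invariant Killing field.
\end{lemma}

\begin{proof}
We first show that an invariant homogeneous harmonic one-form $Y$ on the cone, with $|Y|\sim t^\kappa$ and $-5\le\kappa\le1$, is $\SU(2)^3$-invariant. Let $K_a$ be the Killing fields of an orthonormal basis of $\mathfrak{su}(2)^3$, and work on $\{t=1\}$. Bochner's formula gives
\[\sum_a\|\nabla_{K_a}Y\|^2=\kappa(\kappa+5)\|Y\|^2\le6\|Y\|^2 .\]
Since $\sum|K_a|^2=6t^2$, the quadratic form $W\mapsto\sum|\nabla_WK_a|^2$ has trace $42$ and equals $6$ on $\partial_t$. The isotropy group of the full automorphism group acts irreducibly on $TN$, so this form is $6|W|^2$. Thus $\sum\|\mathcal L_{K_a}Y\|^2\le24\|Y\|^2$. Applying this to each isotypic component and using $24<36$ proves the claim.

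Let $\nu$ be invariant and coexact with eigenvalue $\ell(\ell-1)$, $1<\ell\le4$, and suppose it lies in a non-trivial isotypic component. By \eqref{eq:star}, $t^{\ell-1}\nu$ is harmonic on the cone. Its $\Lambda^2_7$-part is a harmonic one-form with $\kappa=\ell-3$, so it vanishes. Thus $\nu$ is a coclosed primitive $(1,1)$-form. On such forms $\Delta$ equals the Hermitian Laplacian, which equals the Casimir operator \cite{MS}. Hence $\nu=0$. The only $\SU(2)^3$-invariant two-forms are the multiples of $\omega$, which have eigenvalue $12$.

On the sine cone the norm of the Weyl tensor is a non-zero multiple of $\sin^{-2}t$. So a Killing field is tangent to the slices and restricts to Killing fields of $N$. These extend to harmonic one-forms on the cone with $\kappa=1$. If invariant, they are $\SU(2)^3$-invariant, and therefore zero.
\end{proof}

\section{The asymptotically conical bubbles}\label{s:bub}

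\subsection{The Foscolo--Haskins--Nordstr\"om family}

Let $T^2$ act on $N\times\C$ by right multiplication on $N$, and with weight $\pm(2,-2)$ on $z\in\C$. The sign is chosen so that $\Re\bigl(z(e^1+ie^2)\wedge(f^1-if^2)\bigr)$ is preserved. For coprime $m\le n$ put
\[
k=m/n,\qquad K=\{(w_1,w_2)\in T^2:w_1^mw_2^n=1\},\qquad X=X_{m,n}=(N\times\C)/K .
\]
With $a=|z|$, the complement of the zero section is $(0,\infty)\times N/\Gamma_{m,n}$, where
\[\Gamma_{m,n}=\{(w,\varsigma w):\varsigma=\pm1,\ w^{m+n}\varsigma^n=1\}\]
acts on the right. The action of $\SU(2)^2\times\mathrm{Pin}(2)$ extends over the zero section; the element $j$ of the last factor conjugates $z$. We multiply integrals over quotients of $N$ by the order of the group, so that they are computed on $N$.

\begin{thm}[{\cite[Theorem C, Proposition 5.3, Theorem 7.1]{FHN}}]\label{thm:FHN}
The manifold $X$ carries a complete AC torsion-free $\Gt$-structure
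\[
\varphi_k=-k^2e^{123}+f^{123}+d\bigl(a(e^1\wedge f^1+e^2\wedge f^2)+b\,e^3\wedge f^3\bigr).
\]
Here $b$ is a smooth function of $a^2$ with $b(0)=k$ and $b''(0)>0$. For $a>0$ one has $b'>0$ and
\[F(a,b):=4a^2(b+1)(b+k^2)-(b^2-k^2)^2>0 .\]
The function $b$ solves
\begin{equation}\label{eq:ode}
b''=\mathcal R(a,b,b'):=\frac{b'(F_a-2b'F_b)}{2F},
\end{equation}
and $b-a=O(a^{-2})$ as $a\to\infty$. If a dot denotes differentiation by arclength, then $2\dot a^2\dot b=\sqrt F$.
\end{thm}

Primes denote $d/da$, and we have taken $r_0^3=n^{-2}$ in the notation of \cite{FHN}. The decay proved there is $b-a=O(a^{1-\nu_\infty/3})$ with $\nu_\infty=(7+\sqrt{145})/2>9$. Equation \eqref{eq:ode} is the Euler--Lagrange equation of
\[L(a,b,b')=(Fb'/4)^{1/3},\]
and the volume of $\{a\le A\}$ is $\Upsilon\int_0^AL\,da$.

\subsection{Uniform estimates}

From now on constants depend only on $k_0$. The monotonicity in the next proof is a form of the comparison principle in \cite[\S7]{FHN}.

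\begin{lemma}\label{lem:unif}
We have $\max(a,k)\le b\le\bar b:=\sqrt{a^2+k^2}$ and $b'\asymp a/(1+a)$. As a function of $a^2$, $b$ is bounded with all derivatives on compact sets. For $a\ge1$, the function $u=b-a$ satisfies $|u^{(j)}|\le C_ja^{-1-j}$.
\end{lemma}

\begin{proof}
Put $p=(b+1)(b+k^2)$ and $q=(b^2-k^2)^2/p$. Then $F=p(4a^2-q)$ and
\[
\mathcal R=b'\,\frac{4a+b'q_b}{4a^2-q}-b'^2\frac{p_b}p,\qquad
q_{bb}=2+2(1-k^2)\Bigl(\frac{k^4}{(b+k^2)^3}-\frac1{(b+1)^3}\Bigr)>0 .
\]
Also $q_b>0$ for $b>k$, and $p_b/p$ is decreasing. So $\mathcal R$ is strictly increasing in $b$ where $b>k$, $b'>0$ and $F>0$. Direct substitution gives $\mathcal R(a,a,1)=0$ and
\[
\mathcal R(a,\bar b,\bar b')=\frac{4k^2(2\bar b+1+k^2)}{\bar b^2\bigl(3\bar b^2+4(1+k^2)\bar b+5k^2\bigr)}\ge\frac{k^2}{\bar b^3}=\bar b'' .
\]
Hence neither $a-b$ nor $b-\bar b$ has a positive interior maximum. Both are non-positive at $0$ and tend to $0$ at infinity, which proves the barriers.

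Between the barriers $F\asymp a^2(1+a)^2$ and $F_b\asymp a^2(1+a)$. By \eqref{eq:ode}, the function $y=\sqrt F/b'$ satisfies $y'=\frac32F_b/\sqrt F\asymp a$. Thus $b'\asymp a(1+a)/(y(0)+a^2)$. The upper barrier near $a=0$ bounds $y(0)$ from below, and $b(2)\ge2$ bounds it from above.

Put $x=a^2$ and $c=(b-k)/x=\int_0^1b_x(\tau x)\,d\tau$. The equations become
\[
b_x=\frac{\sqrt{F/x}}{2y},\qquad y_x=\frac{3F_b/x}{4\sqrt{F/x}},\qquad
\frac Fx=4p-(b+k)^2xc^2,\qquad\frac{F_b}x=4p_b-4b(b+k)c .
\]
Note that $(xc^2)_x=2cb_x-c^2$. A $C^{j+1}$ bound for $b$ gives a $C^j$ bound for $c$, then $C^{j+1}$ bounds for $y$ and $xc^2$, and so a $C^{j+2}$ bound for $b$.

Finally, for $a\ge1$ we have $0\le u\le k^2/2a$ and
\[|u''|=|\mathcal R(a,a+u,1+u')-\mathcal R(a,a,1)|\le C(a^{-2}|u|+a^{-1}|u'|).\]
Rescaling dyadic intervals to unit length gives the remaining estimates.
\end{proof}

For fixed $k$ the last argument also gives $u'=O(a^{-3})$.

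We shall need limits of $\varphi_k$ as $k$ varies. The circle $\U(1)=T^2/K$ acts freely on $X$. The quotient $Z=(N\times\C)/T^2$ is a complex line bundle over $S^2\times S^2$ which does not depend on $k$. Every $\U(1)$-invariant form on $X$ is $\alpha+\vartheta\wedge\alpha'$, where $\alpha,\alpha'$ are forms on $Z$ and
\[\vartheta=ke^3+f^3,\qquad d\vartheta=-(ke^{12}+f^{12}).\]
This complex makes sense for every real $k$. Locally it consists of the translation-invariant forms on $U\times\R$, with $U\subset Z$. In these terms,
\[
\varphi_k=\vartheta\wedge(f^{12}-ke^{12})+d\Bigl(\Re\bigl(z(e^1+ie^2)\wedge(f^1-if^2)\bigr)+\frac{b-k}{1+k}(e^3-f^3)\wedge\vartheta\Bigr),
\]
and $a^2(e^3-f^3)$ is smooth on $Z$. Along the zero section, positivity depends only on the signs of $k$ and $b''(0)$. By Lemma \ref{lem:unif}, every sequence $\varphi_k$ therefore has a subsequence converging smoothly on compact subsets of $Z$ to a torsion-free structure with the same estimates. We call such a limit a \emph{limit bubble}; its parameter $k$ may be irrational. In the charts $U\times\R$, the $\varphi_k$ have uniformly bounded geometry on compact subsets of $Z$.

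Let $v=v_k=-k^2e^{123}+f^{123}+a_*d\omega_0$ be the harmonic form on $N$ in the class of $\varphi_k$. Define $r$ on the end by $a-a_*=\frac{\sqrt3}{54}r^3$. Then for a fixed large $R_0$ and $r\ge R_0$,
\begin{equation}\label{eq:asy}
\varphi_k=\varphi_C+v+\xi,\qquad \xi=d(u\,e^3\wedge f^3),\qquad|\nabla^j\xi|\le C_jr^{-6-j},
\end{equation}
where $\varphi_C$ is written in the variable $r$. The notation $\{r\le R\}$ includes the compact core. Fix a cut-off function $\eta(r)$ equal to $0$ for $r\le R_0$ and to $1$ for $r\ge2R_0$. Put
\[\varpi=(a-a_*)\omega_0+u\,e^3\wedge f^3,\qquad\hat v=\varphi_k-d(\eta\varpi).\]
The form $\hat v$ is closed on $X$ and equals $v$ for $r\ge2R_0$.

\subsection{The renormalised volume}

If a function of $A$ has an expansion $c_1A^{7/3}+c_2A^{4/3}+c_3A^{1/3}+c+o(1)$ at infinity, call $c$ its finite part. It is unchanged if $A$ is replaced by $A+\mathrm{const}$ or by $\sqrt{A^2+k^2}$. For fixed $k$ we have $L(a,b,b')=L(a,a,1)+O(a^{-5/3})$, so we may define
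\[V(k)=\fp\int_0^AL(a,b,b')\,da .\]

\begin{lemma}\label{lem:J}
The numbers $V(k)$ are bounded. Uniformly in $k$ and $R\ge2R_0$,
\[J(R):=4\int_{r\le R}\psi_k\wedge\hat v+4R\int_Nv\wedge\star v=28\Upsilon V(k)+O(R^{-2}).\]
\end{lemma}

\begin{proof}
By \eqref{eq:Theta}, \eqref{eq:star} and \eqref{eq:asy}, $\psi_k=\psi_C+dr\wedge\star v+O(r^{-6})$. Hence $J'(R)=O(R^{-3})$ uniformly, and $J(\infty)$ exists and is bounded. By Stokes' theorem,
\[
\int_{r\le R}\psi_k\wedge\hat v=7\,\mathrm{Vol}\{r\le R\}-\Upsilon\bigl(2\dot a\dot b(a-a_*)+\dot a^2(b-a_*)\bigr)\big|_{r=R}.
\]
Fix $k$, and recall that $\dot a^3=\sqrt F/2b'$ and $\dot b=b'\dot a$. The boundary term is a combination of $a^{7/3},a^{4/3},a^{1/3}$ up to $O(a^{-2/3})$, and so is $R$. Taking finite parts gives $J(\infty)=28\Upsilon V(k)$.
\end{proof}

\begin{prop}\label{prop:pos}
If $|1-k_-^2-k_+^2|$ is sufficiently small, then $V(k_-)+V(k_+)\ge1/50$.
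\end{prop}

\begin{proof}
For $b\ge\max(a,k)$ we have $F_{bb}=8a^2+4k^2-12b^2\le0$. So $L$ is jointly concave in $(b,b')$ between the barriers. By the Euler--Lagrange equation,
\[
L(a,b,b')-L(a,\bar b,\bar b')+\frac d{da}\bigl(L_{b'}\,(\bar b-b)\bigr)\ge0,
\]
where $L_{b'}$ is evaluated on $b$. The left side is a second-order Taylor remainder, so it is $O(a^{-8/3})$ and integrable. The term $L_{b'}(\bar b-b)$ vanishes at $a=0$, and at infinity it is a multiple of $a^{1/3}$ up to $O(a^{-2/3})$. Taking finite parts and using $\bar b$ as the variable gives
\[
V(k)\ge(3/4)^{1/3}\,\fp\int_k^\infty\bigl(b^4+\alpha b^3+\beta b^2\bigr)^{1/3}db,\qquad\alpha=\tfrac43(1+k^2),\quad\beta=\tfrac53k^2 .
\]
Since $(1+x)^{1/3}\ge1+x/3-x^2/9$ for $x\ge0$, the integrand exceeds
\[b(b+\alpha)^{1/3}+\tfrac13\beta(b+\alpha)^{-2/3}-\tfrac1{9k}\beta^2(b+\alpha)^{-5/3}\]
by a non-negative integrable function. Put $y=k+\alpha$. The finite part of the integral is then at least
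\[
y^{1/3}\Bigl(-\tfrac37y^2+\tfrac34\alpha y-\beta-\frac{\beta^2}{6ky}\Bigr)
=y^{1/3}\Bigl(\tfrac47(1+k^2)^2-\tfrac17k(1+k^2)-\tfrac{44}{21}k^2-\frac{25k^3}{54y}\Bigr).
\]
Now use $2k\le1+k^2$, $y\ge\frac{11}3k$ and $\frac{44}{21}+\frac{25}{198}<\frac{20}9$. We obtain
\[V(k)\ge(3/4)^{1/3}y^{1/3}\Pi,\qquad\Pi=\tfrac12(1+k^2)^2-\tfrac{20}9k^2 .\]

This lower bound is continuous in $k$, and $(3/4)^{1/3}/36>1/50$. So it suffices to prove
\[\Sigma:=y_-^{1/3}\Pi_-+y_+^{1/3}\Pi_+\ge\tfrac1{36}\qquad\text{when }k_\pm^2=\tfrac12\pm x,\quad0\le x\le\tfrac12 .\]
Here $\Pi_\pm=\frac1{72}\mp\frac{13}{18}x+\frac12x^2$ and $y_\pm\ge\frac43$. If $\Pi_+\ge0$, then $\Sigma\ge\Pi_-+\Pi_+\ge\frac1{36}$. Suppose $\Pi_+<0$. Since $k_+-k_-\le2x$, we have $y_+/y_-\le1+\frac72x$. Therefore
\[
\Sigma\ge y_-^{1/3}\bigl(\Pi_-+(1+\tfrac76x)\Pi_+\bigr)\ge\tfrac1{36}+x^2-\tfrac{91}{108}x^2\ge\tfrac1{36}.\qedhere
\]
\end{proof}

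\section{The compact manifolds and the balancing condition}\label{s:bal}

\subsection{Gluing and topology}

Let $D$ be admissible. Put $X_\pm=X_{m_\pm,n_\pm}$, $\Gamma_-=\Gamma_{m_-,n_-}$ and $\Gamma_+=\sigma\Gamma_{m_+,n_+}\sigma$. The group $\Gamma_+$ consists of the maps
\[(g_1,g_2)\mapsto(w^{-1}g_1,\varsigma g_2),\qquad w^{m_++n_+}\varsigma^{n_+}=1 .\]
So $\Gamma=\Gamma_-\Gamma_+$ is an abelian group of automorphisms of $N$, normalised by $G$.

The group $\Gamma/\Gamma_-$ acts freely on $X_-$. Indeed, if $(w,\varsigma)\in\Gamma_+$ has a fixed point, it has one on the zero section, and then $w^{m_-}\varsigma^{n_-}=1$. Admissibility gives $w=\pm1$, so this element lies in $\Gamma_-$. It follows that $\Gamma$ acts freely on $N$. Conjugating by $\sigma$ gives the same statement for $X_+$, and we denote both quotients by $X_\pm/\Gamma$.

Given small $\eps_\pm>0$, identify a point $(r,x)$ on the end of $X_-$ with $(\eps_-r,x)$ in the sine cone, and a point $(r,x)$ on the end of $X_+$ with $\iota(\eps_+r,x)$. Gluing $X_-/\Gamma$ to $X_+/\Gamma$ along $t=\pi/2$ gives a closed $G$-manifold $M=M(D)$. Its diffeomorphism type does not depend on $\eps_\pm$. Put $v_-=v_{k_-}$ and $v_+=\sigma^*v_{k_+}$. By \eqref{eq:sigma},
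\begin{equation}\label{eq:mismatch}
[v_-]=[f^{123}]-k_-^2[e^{123}],\qquad[v_-]-[v_+]=\delta\,[e^{123}],\qquad\int_Nv_+\wedge v_-=\delta\Upsilon .
\end{equation}

\begin{prop}\label{prop:top}
$M(D)$ is simply connected with $b_2=2$, and $b_3=0$ if $\delta\ne0$. Every point of the arc $k_-^2+k_+^2=1$, $k_\pm>k_0$, is the limit of a sequence of admissible data with $\delta>0$ for which the $M(D)$ have infinitely many homotopy types.
\end{prop}

\begin{proof}
The $X_\pm$ are simply connected, so $\pi_1(M)=\Gamma/\Gamma_-\Gamma_+=1$. They retract onto $S^2\times S^3$, and $\Gamma$ acts trivially on cohomology. The image of $H^3(X_\pm;\R)$ in $H^3(N;\R)$ is spanned by $v_\pm$. The Betti numbers follow from \eqref{eq:mismatch} and the Mayer--Vietoris sequence.

If $m_\pm\le n_\pm$ and $m_-+n_-=m_++n_+=p$ is an odd prime, then $D$ is admissible. The ratios so obtained become dense as $p\to\infty$, which gives the required sequences.

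For such data the Sylow $p$-subgroup of $\Gamma$ is $\Z_p^2$, with one factor in each $\Gamma_\pm$. Take coefficients in $\mathbb F_p$. Then $\dim H^2(N/\Gamma)=3$ and $\dim H^2(X_\pm/\Gamma)\le2$, and the Mayer--Vietoris map in degree one is an isomorphism. Since $\dim H^2(M)\ge2$, the map $H^2(X_-/\Gamma)\oplus H^2(X_+/\Gamma)\to H^2(N/\Gamma)$ is not onto. So $H^3(M;\mathbb F_p)\ne0$. For a given manifold with $b_3=0$ this happens for only finitely many $p$.
\end{proof}

\subsection{The balancing condition}

\begin{defn}\label{def:des}
A sequence of $\Gt$-structures $\varphi$ on manifolds $M(D)$, with $D$ allowed to vary, \emph{desingularises the sine cone with scales $\eps_\pm\to0$} if, under the identifications above:
\begin{enumerate}
\item[(i)] for each $R$, $\eps_\pm^{-3}\varphi-\varphi_{k_\pm}\to0$ uniformly on $\{r\le R\}\subset X_\pm$;
\item[(ii)] for some fixed $C$ and $\gamma>2$, $|\varphi-\varphi_S|\le C\bigl((\eps_-/t)^\gamma+(\eps_+/(\pi-t))^\gamma\bigr)$ for $R_0\eps_-\le t\le\pi-R_0\eps_+$.
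\end{enumerate}
\end{defn}

For such a sequence write $E=d\varphi-4\Theta(\varphi)$, and for $h\in\cH$ define
\[\Phi_h(t)=\int_{\{t\}\times N}\varphi\wedge h_t=\int_{\{t\}\times N}(\varphi-\varphi_S)\wedge h_t .\]
Apply Stokes' theorem to $(\varphi-\varphi_S)\wedge h_t$. The terms linear in $\varphi-\varphi_S$ cancel by \eqref{eq:Theta} and \eqref{eq:ht}, and $|h_t|\le C|h|\sin^{-3}t$. So, wherever $\varphi-\varphi_S$ is small,
\begin{equation}\label{eq:flux}
\Phi_h(t_2)-\Phi_h(t_1)=\int_{t_1\le t\le t_2}E\wedge h_t+O\Bigl(|h|\int_{t_1}^{t_2}\sin^3t\,\sup_N|\varphi-\varphi_S|^2dt\Bigr).
\end{equation}

\begin{lemma}\label{lem:flux}
Suppose that $\eps_+/\eps_-$ is bounded. Write $\eps=\eps_-$, $v=v_-$ and $\chi_-=\hat v+\eta(v_t-v)$. For fixed $T\in(0,\pi/2]$,
\[\Phi_v(T)-\int_{t\le T}E\wedge\chi_-=28\Upsilon V(k_-)\,\eps^4+o(\eps^4).\]
\end{lemma}

\begin{proof}
Fix a large $R$. On $\{r\le R\}\subset X_-$ we have $\chi_-=\hat v+4\eps\,\eta r\star v+O(\eps^2)$ in $C^1$. By Stokes' theorem and (i),
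\[
\Phi_v(R\eps)-\int_{r\le R}E\wedge\chi_-=\int_{r\le R}\bigl(4\Theta(\varphi)\wedge\chi_--\varphi\wedge d\chi_-\bigr)=\eps^4\bigl(J(R)+o(1)\bigr).
\]
By (ii), the error term in \eqref{eq:flux} on $[R\eps,T]$ is $O(\eps^4R^{4-2\gamma})$. Now use Lemma \ref{lem:J} and let $R\to\infty$.
\end{proof}

\begin{thm}\label{thm:nec}
If a sequence of nearly parallel structures desingularises the sine cone with scales $\eps_\pm$, then $\eps_+/\eps_-\to1$, eventually $\delta>0$, and $\delta=\bigl(28(V(k_-)+V(k_+))+o(1)\bigr)\eps_-$.
\end{thm}

\begin{proof}
By symmetry and passing to subsequences, we may assume $\eps=\eps_-\ge\eps_+$. Define $w\in\cH$ by $\int_Nw\wedge h=\Phi_h(\pi/2)$ for all $h$. For fixed large $R$, (i) and \eqref{eq:ht} give
\[
\Phi_h(R\eps_-)=\eps_-^3\int_Nv_-\wedge h+o(\eps^3),\qquad\Phi_h(\pi-R\eps_+)=\eps_+^3\int_Nv_+\wedge h+o(\eps^3).
\]
By \eqref{eq:flux} and (ii), $\Phi_h$ varies by $O(\eps^4)$ between these two slices. Hence $w=\eps_\pm^3v_\pm+o(\eps^3)$ for both signs. Comparing coefficients of $[f^{123}]$ gives $\eps_+/\eps_-\to1$.

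Lemma \ref{lem:flux} now applies at both ends. Since $\sigma$ reverses orientation, it gives
\[\int_Nw\wedge v_\pm=\mp28\Upsilon V(k_\pm)\eps^4+o(\eps^4).\]
By \eqref{eq:mismatch}, $\int_Nw\wedge(v_--v_+)=\delta\eps^3(\Upsilon+o(1))$. This proves the formula for $\delta$. In particular $\delta\to0$, and then $\delta>0$ by Proposition \ref{prop:pos}.
\end{proof}

\begin{rem}
The first half of the proof explains the choice of $\sigma$. If we glued by $(g_1,g_2)\mapsto(g_2,g_1)$, preserving cohomogeneity one, the two classes would be $[f^{123}-k_-^2e^{123}]$ and $[e^{123}-k_+^2f^{123}]$. These are never positive multiples of each other. In particular, doubling the $C_7$ bubble in this way gives no desingularising sequence.
\end{rem}

\section{The approximate solution and its linearisation}\label{s:lin}

Assume from now on that $\delta>0$ is small. Put
\[\eps_*=\frac{\delta}{28(V(k_-)+V(k_+))},\qquad\eps_-=\eps_+=\eps\in[\eps_*/2,\,2\eps_*].\]
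By Lemma \ref{lem:J} and Proposition \ref{prop:pos}, $\eps\asymp\delta$. Let $\rho$ be an invariant weight function on $M$, comparable to $\eps$ on the two cores and to $\sin t$ between them. For a tensor $T$ we now write $T=O(f)$ if $|\nabla^jT|\le C_jf\rho^{-j}$ for all $j$. Norms are computed on the covers $X_\pm$ and $(0,\pi)\times N$, and integrals over $M$ are multiplied by $|\Gamma|$. Thus $\int_M\rho^s\asymp\int_\eps^1x^{s+6}dx$.

\subsection{The approximate solution}

Let $\theta(t)$ increase from $0$ at $t=1$ to $1$ at $t=\pi-1$, and be constant near these points. Define a three-form $\chi_*$ on $M$ as follows. It is $\chi_-$ for $t\le1$, the corresponding form on $X_+$ for $t\ge\pi-1$, and
\[\chi_*=e^{4t\star}\bigl(v_-+\theta(t)(v_+-v_-)\bigr)\qquad\text{for }1\le t\le\pi-1 .\]
Let $\eta_1(t)$ equal $1$ for $t\le\frac12$ and $0$ for $t\ge1$. On the half $t\le\pi/2$, with $k=k_-$ and $v=v_-$, put
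\[
\varphi_0=\begin{cases}
\eps^3\varphi_k+\eta(r)\bigl(\varphi_S-\varphi_C+\eps^3(v_t-v)\bigr),&t\le\frac12,\\
\varphi_S+\eps^3\chi_*+\eps^3\eta_1\xi,&t\ge2R_0\eps .
\end{cases}
\]
Here $\varphi_C$ is written in the variable $t=\eps r$. The two formulas agree on the overlap by \eqref{eq:asy}. Define $\varphi_0$ in the same way on the other half. This is an invariant $\Gt$-structure satisfying Definition \ref{def:des} with $\gamma=3$. Let $g_0$, $\psi_0$ and $*$ be its metric, four-form and Hodge star, and put
\[E=d\varphi_0-4\psi_0,\qquad P\chi=d\chi+4*\chi .\]

\begin{lemma}\label{lem:err}
Both $E$ and $dE$ are $O((\eps/\rho)^6)$, apart from terms $O(\eps^4)$ supported in $1\le t\le\pi-1$. Moreover $|\chi_*|\le C\rho^{-3}$, $|P\chi_*|\le C(\eps^3\rho^{-6}+\eps)$, $|\Ric(g_0)-6g_0|\le C\eps^{1/2}\rho^{-2}$, and
\begin{equation}\label{eq:obs}
\int_ME\wedge\chi_*=\Upsilon\eps^3\bigl(\delta-28(V(k_-)+V(k_+))\eps\bigr)+o(\eps^4).
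\end{equation}
\end{lemma}

\begin{proof}
On $\{r\le2R_0\}$ we have $\varphi_0=\eps^3\varphi_k+O(\eps)$. So $E$ and $dE=-4d\psi_0$ are $O(1)$ there. For $2R_0\eps\le t\le\frac12$, equations \eqref{eq:Theta} and \eqref{eq:ht} give
\[
E=-4\bigl(\Theta(\varphi_S+\eps^3v_t+\eps^3\xi)-\psi_S+\eps^3*_Sv_t\bigr)=O((\eps/t)^6).
\]
Replacing $(\varphi_S,v_t)$ by $(\varphi_C,v)$ changes this expression by $O(t(\eps/t)^6)$. It also makes it closed, because $\varphi_k$ is torsion-free. Hence $dE=O((\eps/t)^6)$. For $\frac12\le t\le\pi-\frac12$,
\begin{equation}\label{eq:Emid}
E=\eps^3\dot\theta\,dt\wedge e^{4t\star}(v_+-v_-)+O(\eps^6),
\end{equation}
and $v_+-v_-=O(\delta)$.

The bounds for $\chi_*$ follow from \eqref{eq:ht}, since $\varphi_0-\varphi_S=O((\eps/\rho)^3)$ outside the cores. For the Ricci tensor, use this estimate where $\rho\ge\eps^{1/2}$, and $\varphi_0-\eps^3\varphi_k=O(\rho)$ where $\rho\le\eps^{1/2}$.

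Apply Lemma \ref{lem:flux} to $\varphi_0$ with $T=1$. Since $\Phi_v(1)=0$, the region $t\le1$ contributes $-28\Upsilon V(k_-)\eps^4+o(\eps^4)$ to \eqref{eq:obs}. The other end is symmetric. The map $e^{4t\star}$ preserves the intersection form, so by \eqref{eq:Emid} and \eqref{eq:mismatch} the middle region contributes $\eps^3\delta\Upsilon+O(\eps^6)$.
\end{proof}

\subsection{The model problems}

Fix $\beta=-15/4$, and put $\bar\varphi=\sin^2t\,dt\wedge\omega+\sin^3t\,\Re(e^{-it}\Omega)$. Then $\langle\bar\varphi,\varphi_S\rangle=3+4\cos2t$.

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item[(a)] On the sine cone, the invariant solutions of $d\chi+4*\chi=0$ with $|\chi|\le C\sin^\beta t$ are the forms $h_t+c\bar\varphi$, with $h\in\cH$ and $c\in\R$.
\item[(b)] On the cone, a closed and coclosed three-form with $|\chi|\le Ct^\beta$ vanishes.
\item[(c)] On a limit bubble, a $\U(1)$-invariant closed and coclosed three-form which is $O(r^\beta)$ at infinity vanishes.
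\end{enumerate}
\end{lemma}

\begin{proof}
Write $\chi=\alpha+dt\wedge\nu$. In (a), equation \eqref{eq:star} gives
\[\dot\alpha-d\nu=4\star\alpha,\qquad d\alpha=-4\sin^2t\star\nu .\]
So $\nu$ is coexact, and the harmonic part of $\alpha$ is some $h_t$. Let $\nu_0$ be an invariant coexact eigenform with eigenvalue $\ell(\ell-1)$, $\ell>1$. The corresponding components $\alpha=A\,d\nu_0+B\star d\nu_0$ and $\nu=H\nu_0$ satisfy
\[
4A=\dot B,\qquad4H\sin^2t=\ell(\ell-1)B,\qquad-\ddot B+\frac{\ell(\ell-1)}{\sin^2t}B=16B .
\]
The bound on $\nu$ gives $|B|\le C\sin^{1/4}t$, so $B$ vanishes to order $\ell$ at both ends. The ground state of the last operator is $\sin^\ell t$, with eigenvalue $\ell^2$. Thus $B\ne0$ forces $\ell\le4$. By Lemma \ref{lem:gap}, we may then take $\nu_0=\omega$, $\ell=4$ and $B=\sin^4t$, which gives $3\bar\varphi$.

In (b), $\alpha$ is closed, $\nu$ is coclosed, $\dot\alpha=d\nu$ and $\partial_t(t^2\star\nu)=-d\star\alpha$. Recall that $b_2(N)=0$. The harmonic part of $\alpha$ is constant, and has norm $\sim t^{-3}$. The other components are combinations of $d(t^{\ell-1}\nu_0)$ and $d(t^{-\ell}\nu_0)$, of norms $\sim t^{\ell-4}$ and $t^{-\ell-3}$. None of these exponents lies in $(-4,-3)$, so no component is $O(t^\beta)$ at both $0$ and $\infty$.

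In (c), since $\beta<-3$, radial integration from infinity gives a primitive of $\chi$ on the end which is $O(r^{\beta+1})$. So $\chi$ is cohomologous to a compactly supported form. Compactly supported cohomology of the complex of forms $\alpha+\vartheta\wedge\alpha'$ fits into the Gysin sequence
\[H^3_c(Z)\longrightarrow H^3_c\longrightarrow H^2_c(Z)\xrightarrow{\ d\vartheta\ }H^4_c(Z).\]
By the Thom isomorphism, $H^3_c(Z)=0$ and the last map is injective. Thus $H^3_c=0$, and $\chi$ has a global primitive which is $O(r^{\beta+1})$. Integration by parts gives $\int_{r\le R}|\chi|^2=O(R^{2\beta+7})$, which tends to zero.
\end{proof}

\subsection{Uniform estimates on $M$}

Let $C^{j,1/2}_\beta$ be the H\"older space with weight $\rho^\beta$, each derivative losing one power of $\rho$. Let $\cX$ be the space of invariant three-forms in $C^{1,1/2}_\beta$. Let $\cY$ be the space of invariant four-forms with finite norm
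\[\|\zeta\|_\cY=\|\zeta\|_{C^{0,1/2}_{\beta-1}}+\|d\zeta\|_{C^{0,1/2}_{\beta-1}}+\int_M\rho^{-3}|\zeta| .\]
Lemma \ref{lem:err} gives
\begin{equation}\label{eq:pair}
\|E\|_\cY\le C\eps^4,\qquad\Bigl|\int\zeta\wedge\chi_*\Bigr|\le C\|\zeta\|_\cY,\qquad\int|\chi||P\chi_*|\le C\eps^{1/4}\|\chi\|_\cX .
\end{equation}
Fix a non-zero bump function $\theta_0(t)\ge0$ supported in $|t-\pi/2|<\frac14$, where $3+4\cos2t<0$. Put
\[\zeta_1=\theta_0*_S\chi_*,\qquad\zeta_2=\theta_0\psi_0,\qquad\cX_0=\Bigl\{\chi\in\cX:\int\chi\wedge\zeta_1=\int\chi\wedge\zeta_2=0\Bigr\}.\]
Then $\int\zeta_1\wedge\chi_*\ge c>0$ and $\int\zeta_2\wedge\chi_*=O(\eps^3)$.

\begin{prop}\label{prop:inv}
For small $\delta$, the map $(\chi,s_1,s_2)\mapsto P\chi+s_1\zeta_1+s_2\zeta_2$ is an isomorphism $\cX_0\oplus\R^2\to\cY$, with uniformly bounded inverse.
\end{prop}

\begin{proof}
Split $\chi=\chi'+\chi''$ into closed and coexact parts. By Hodge theory, $\chi\mapsto4*\chi'+d\chi''$ is an isomorphism $\cX\to\cY$, and $\chi\mapsto4*\chi''$ is compact. So our map is Fredholm of index zero, and it suffices to bound it below uniformly.

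Suppose instead that $\delta\to0$, $\|\chi\|_\cX+|s|=1$ and $\|P\chi+s_1\zeta_1+s_2\zeta_2\|_\cY\to0$ along a sequence. Pass to a subsequence along which $s$ and the bubbles converge, so that $v_\pm$ have a common limit $v$. Since $\int P\chi\wedge\chi_*=\int\chi\wedge P\chi_*$, pairing with $\chi_*$ and using \eqref{eq:pair} gives $s_1\to0$.

A further subsequence of $\chi$ converges on compact subsets of the sine cone to a form $\chi_\infty$ with
\[d\chi_\infty+4*\chi_\infty=-s_2\theta_0\psi_S,\qquad|\chi_\infty|\le C\sin^\beta t .\]
Pair this equation with $\bar\varphi$. The boundary terms vanish since $\beta>-6$, and $\int\theta_0\psi_S\wedge\bar\varphi\ne0$. So $s_2\to0$, and Lemma \ref{lem:model}(a) gives $\chi_\infty=h_t+c\bar\varphi$. By \eqref{eq:pair} again,
\[\int_{\{1\}\times N}\chi\wedge\chi_*=\int_{t\le1}\bigl(P\chi\wedge\chi_*-\chi\wedge P\chi_*\bigr)\longrightarrow0 .\]
Hence $\int_Nh\wedge v=0$, so $h\in\R v$. The two conditions defining $\cX_0$ now force $c=0$ and $h=0$.

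Since $dP\chi=4d*\chi$, the Schauder estimate for $d+d^*$ at scale $\rho$ gives
\[\|\chi\|_\cX\le C\bigl(\|P\chi\|_\cY+\sup\rho^{-\beta}|\chi|\bigr).\]
The constant is uniform by Section \ref{s:bub}. So there are points at which $\rho^{-\beta}|\chi|\ge c>0$, and $\rho\to0$ at these points because $\chi_\infty=0$. Rescale the metric so that $\rho=1$ there, and normalise $\chi$ to have unit norm there. A subsequence converges to a non-zero closed and coclosed form. It lives on the cone if $\rho/\eps\to\infty$, and on a limit bubble otherwise. In both cases it is $O(r^\beta)$, which contradicts Lemma \ref{lem:model}(b) or (c).
\end{proof}

\begin{lemma}\label{lem:one}
There are $c,C>0$ such that, for small $\delta$, every invariant $g_0$-coclosed one-form $Y$ satisfies
\[\|\rho^{-1}Y\|\le C\|dY\|,\qquad\|dY\|^2\ge(12+c)\|Y\|^2\]
in $L^2(g_0)$.
\end{lemma}

\begin{proof}
Let $x$ be the distance from the zero section in one of the caps. By Lemma \ref{lem:unif}, $\rho\asymp\eps+x$ and the volume density is comparable to $x(\eps+x)^5dx$. Integration by parts in $x$, with a cut-off in the middle of $M$, gives the Hardy inequality $\|\rho^{-1}Y\|\le C(\|\nabla Y\|+\|Y\|)$. For coclosed $Y$, the Bochner formulas read
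\[\|dY\|^2=\|\nabla Y\|^2+\int\Ric(Y,Y)=\tfrac12\|\mathcal L_Yg_0\|^2+2\int\Ric(Y,Y).\]
By Lemma \ref{lem:err} and the Hardy inequality, $\int\Ric(Y,Y)=6\|Y\|^2+o(1)(\|\nabla Y\|^2+\|Y\|^2)$. This gives the first inequality.

If the second fails, there is a sequence with $\delta\to0$, $\|Y\|=1$, $\|\nabla Y\|$ bounded and $\|\mathcal L_Yg_0\|\to0$. The Hardy inequality prevents concentration at the vertices. So a subsequence converges to a non-zero invariant Killing field on the sine cone, contradicting Lemma \ref{lem:gap}.
\end{proof}

\section{Compact solutions}\label{s:sol}

\begin{thm}\label{thm:main}
There is $\delta_0>0$ such that, for every admissible $D$ with $k_\pm\ge k_0$ and $0<\delta<\delta_0$, the manifold $M(D)$ carries a $G$-invariant proper nearly parallel $\Gt$-structure which is not locally homogeneous. As $\delta\to0$, these structures desingularise the sine cone with $\eps_-=\eps_+\asymp\delta$. The convergence is smooth on compact subsets of the sine cone and, after rescaling, on compact subsets of the bubbles.
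\end{thm}

\begin{proof}
\emph{Step 1: a weaker equation.} For a three-form $\chi$, define a function $f_\chi$ and a one-form $Y_\chi$ by
\[*\bigl(\tfrac{28}3\pi_1+8\pi_7\bigr)\chi=f_\chi\psi_0+Y_\chi\wedge\varphi_0 .\]
We look for $(\chi,s_1,s_2)\in\cX_0\oplus\R^2$ such that $\varphi=\varphi_0+\chi$ solves
\begin{equation}\label{eq:weak}
d\varphi=(4-f_\chi-s_2\theta_0)\,\Theta(\varphi)-Y_\chi\wedge\varphi-s_1\zeta_1 .
\end{equation}
By \eqref{eq:Theta}, this is equivalent to
\begin{equation}\label{eq:fixed}
P\chi+s_1\zeta_1+s_2\zeta_2=-E+Q(\chi,s_2),
\end{equation}
where $Q$ is a smooth pointwise function vanishing to second order at zero.

On the ball of radius $C\eps^4$ in $\cX_0\oplus\R^2$ we have $|\chi|\le C\eps^4\rho^\beta\le C'\eps^{1/4}$. Also $\int\rho^{2\beta-3}\le C\eps^{-7/2}$. So on this ball $Q$ has Lipschitz constant $O(\eps^{1/4})$ as a map into $\cY$. By \eqref{eq:pair}, Proposition \ref{prop:inv} and the contraction principle, \eqref{eq:fixed} has a unique solution in such a ball.

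Equation \eqref{eq:fixed} and its exterior derivative determine $d\chi$ and $d*\chi$ up to terms that are small multiples of $\nabla\chi$ or of lower order. Elliptic regularity therefore shows that $\chi$ is smooth and that $\chi=O(\eps^4\rho^\beta)$ with all derivatives. For fixed $D$, identify the manifolds for different $\eps$ by radial diffeomorphisms. The solution then depends continuously on $\eps$.

\emph{Step 2: the choice of scale.} Pair \eqref{eq:fixed} with $\chi_*$. By \eqref{eq:pair} and \eqref{eq:obs},
\[
s_1\int\zeta_1\wedge\chi_*=-\Upsilon\eps^3\bigl(\delta-28(V(k_-)+V(k_+))\eps\bigr)+o(\eps^4).
\]
By Proposition \ref{prop:pos}, the right side is negative at $\eps=\eps_*/2$ and positive at $\eps=2\eps_*$ once $\delta$ is small. Choose $\eps$ in between with $s_1=0$.

\emph{Step 3: the remaining torsion vanishes.} Now Lemma \ref{lem:conf} applies to \eqref{eq:weak}, with $\lambda=4-f_\chi-s_2\theta_0>0$. It gives an invariant structure
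\begin{equation}\label{eq:final}
\tilde\varphi=\varphi_0+O(\eps^4\rho^{-15/4}),\qquad d\tilde\varphi=4\tilde\psi+Y\wedge\tilde\varphi,
\end{equation}
where $Y$ is invariant and satisfies \eqref{eq:curl}. The metric of $\tilde\varphi$ is $(1+o(1))g_0$, and $|d\tilde\psi|\le o(1)\rho^{-1}$ by Lemma \ref{lem:err}.

Write $Y=Y_c+df$ with $Y_c$ coclosed for $g_0$. By \eqref{eq:curl} and Stokes' theorem,
\[-2\langle df,Y\rangle_{\tilde g}=\int df\wedge dY_c\wedge\tilde\psi=\int df\wedge Y_c\wedge d\tilde\psi .\]
Passing to $g_0$-norms and using Lemma \ref{lem:one} and \eqref{eq:curl}, we get
\[\|df\|\le o(1)\bigl(\|Y\|+\|\rho^{-1}Y_c\|\bigr)\le o(1)\|Y\| .\]
Therefore
\[(12+o(1))\|Y\|^2=\|dY_c\|^2\ge(12+c)\|Y_c\|^2=(12+c-o(1))\|Y\|^2 .\]
So $Y=0$ for small $\delta$, and $\tilde\varphi$ is nearly parallel. The convergence statements follow from \eqref{eq:final}, with $\gamma=3$ in Definition \ref{def:des}.

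\emph{Step 4: holonomy and inhomogeneity.} Pull $\tilde\varphi$ back to the fixed simply connected region $(1,\pi-1)\times N$, where it converges smoothly to $\varphi_S$. Killing spinors are the parallel sections of a connection, so the dimension of the space of them is upper semicontinuous. The cone over the sine cone is $\R\times C(N)$, which has holonomy $\Gt$ and one parallel spinor of each chirality. Hence for small $\delta$ the space of Killing spinors on $M$, with the Killing constant of $\tilde\varphi$, is one-dimensional. Since $M$ is simply connected, its cone has holonomy $\mathrm{Spin}(7)$ by \cite{Ba}.

Finally, the curvature is bounded near $t=\pi/2$, but it reaches order $\eps^{-2}$ on the bubbles, which are asymptotic to a non-flat cone. So the metric is not locally homogeneous.
\end{proof}

\begin{rem}
Theorems \ref{thm:nec} and \ref{thm:main} together say that a sequence of admissible data carries desingularising nearly parallel structures, from some index on, if and only if $\delta\to0$ through positive values. The $C_7$ metric has $k=1$ and sits at an endpoint of the arc. It is not itself a bubble of such a sequence, since $k_-=1$ gives $\delta<0$. As $k_0$ is arbitrary, however, every ratio in $(0,1)$ is a limit of ratios of bubbles in compact examples.
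\end{rem}

\end{document}
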